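\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\WR}{\mathcal{WR}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\title[Euclidean tangent cones of Ricci limit spaces]{The possible dimensions of Euclidean tangent cones of Ricci limit spaces}
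\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N\geq3$, we determine which sets of Euclidean spaces occur as the Euclidean tangent cones at one point of a limit of $N$-manifolds with a lower Ricci bound. Every subset of $\{\R^1,\dots,\R^{N-1}\}$ occurs, except for $\{\R^1,\R^2\}$ when $N=3$. This gives the optimal form of an example of Li and Zhou. For $N\geq4$ we also construct a limit of $N$-manifolds at whose generic point every unbounded closed convex subset of $\R^{N-1}$ is a tangent cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{limit of $N$-manifolds} we mean a pointed measured Gromov--Hausdorff limit
\[
(M_i^N,g_i,\nu_i,p_i)\stackrel{GH}{\longrightarrow}(X,d,\nu,p),\qquad \Ric_{g_i}\geq-\lambda,
\]
where the $M_i$ are complete and without boundary, and $\nu_i$ is the normalized volume. Following Cheeger--Colding \cite{CC97}, a point lies in the weak regular set $\WR_k(X)$ if at least one of its tangent cones is $\R^k$, and in the regular set $\mathcal R_k(X)$ if all of them are. By Colding--Naber \cite{CN12}, exactly one $\mathcal R_k(X)$ has positive measure. This $k$ is the rectifiable dimension $\dim X$. We study the set
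\[
E(x)=\{k\geq1: x\in\WR_k(X)\},\qquad x\in X.
\]

Without collapsing, $E(x)$ is empty or equal to $\{N\}$ \cite{CC97}. In general $E(x)\subset\{1,\dots,\dim X\}$, because the rectifiable dimension is lower semicontinuous under convergence \cite{KL,Kit}. Regular points are quite rigid: Chen \cite{Chen} proved that $\mathcal R_1(X)\neq\emptyset$ forces $X$ to be one-dimensional, and a recent preprint of Ren \cite{Ren} shows that all regular points have the same dimension. Weakly regular points are not. Menguy \cite{Men} found one which is not regular, and Li--Zhou \cite{LZ} showed that $E(x)$ can have several elements. For $l\geq k\geq3$, their main theorem gives a limit of $(k+l+1)$-manifolds, of rectifiable dimension $k+l-1$, with $\{k,l\}\subset E(x)$. Their second theorem gives $S\subset E(x)$ for any finite set $S$ of integers $k\geq3$, using manifolds of dimension $5+\sum_{k\in S}(k-1)$. In this paper we find all the possibilities for $E(x)$ in every dimension.

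\begin{theorem}\label{thm-main}
Let $N\geq3$ and $S\subset\{1,\dots,N\}$. There exist a limit $X$ of $N$-manifolds and a point $x\in X$ with $E(x)=S$ if and only if
\begin{enumerate}
\item[(i)] $S=\{N\}$, or
\item[(ii)] $N\notin S$ and $(N,S)\neq(3,\{1,2\})$.
\end{enumerate}
In case {\rm(ii)}, $X$ can be chosen to be a compact limit of closed $N$-manifolds with $\Ric>0$, with $\dim X=N-1$.
\end{theorem}

\begin{remark}
For $l>k\geq1$, it follows that $\WR_k\cap\WR_l$ is nonempty in some limit of $N$-manifolds exactly when $N\geq\max\{l+1,4\}$. For $l\geq3$ the rectifiable dimension can have its least possible value $l$. The case $(N,S)=(3,\{1\})$ shows that Chen's theorem fails for $\WR_1$.
\end{remark}

The exception in (ii) comes from the following regularity theorem.

\begin{theorem}\label{thm-three}
If $X$ is a limit of $3$-manifolds, then $\WR_2(X)=\mathcal R_2(X)$.
\end{theorem}

In higher dimensions the construction also gives a continuum of prescribed tangent cones, at most points in the sense of Baire.

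\begin{theorem}\label{thm-generic}
For every $N\geq4$ there is a compact limit $X$ of closed $N$-manifolds with $\Ric>0$, with $\dim X=N-1$, and a dense $G_\delta$ subset of $X$ at each point of which every pointed unbounded closed convex subset of $\R^{N-1}$ is a tangent cone. In particular, $\WR_1(X)\cap\dots\cap\WR_{N-1}(X)$ is residual in $X$.
\end{theorem}

\begin{remark}
Taking products with collapsing tori, we see that for $N>m\geq3$ every subset of $\{1,\dots,m\}$ occurs as $E(x)$ in an $m$-dimensional limit of $N$-manifolds. If both $N$ and $\dim X$ are prescribed, one case is not decided here, namely $\dim X=2$, $N\geq4$ and $E(x)=\{1,2\}$. Bru\`e--Deng \cite{BD} show that such a point cannot be interior to a geodesic. We also note that Theorem \ref{thm-generic} does not contain the second theorem of \cite{LZ}, which realizes finitely many Riemannian cones whose cross sections may have nontrivial topology.
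\end{remark}

The examples of \cite{LZ} are multiply warped products around a fixed center, with one sphere factor for each prescribed cone. We instead collapse a single circle over a manifold with convex boundary, and we move the base point at every stage. Near a boundary point, a slowly varying flat metric turns the half-space into an arbitrarily thin convex cone. Seen from a point away from its vertex, such a cone looks like $\R^k$ at one scale and like the half-space again at smaller scales.

Several ingredients have earlier sources. The slow deformation of a cone is an idea of Colding--Naber \cite{CN13}. Repeated insertion of local models with the help of a warped fiber is due to Hupp--Naber--Wang \cite{HNW}, and Zhou \cite{Zhou} used it to make holes, with fiber $\sphere^2$. Our Model II is a version of the surgeries of Sha--Yang \cite{SY} and Anderson \cite{And}. The use of local covers for Theorem \ref{thm-three} follows Kapovitch--Wilking \cite{KW} and Naber--Zhang \cite{NZ}. Naber and Zhang assume that the local fundamental group is large, and in our situation Lemma \ref{lem-top} supplies this.

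\section{Warped products with circle fibers}

This section describes the manifolds with boundary on which the construction takes place. Throughout, $n=N-1\geq2$.

For a metric $g$ and a positive function $u$ on an $n$-manifold, the Ricci tensor of $g+u^2d\theta^2$ equals $\Ric_g-u^{-1}\nabla^2u$ on horizontal vectors and $-u^{-1}\Delta u$ on unit vertical vectors, and it has no mixed terms. We therefore call the pair $(g,u)$ \emph{positive} if
\begin{equation}\label{eq-pos}
u\Ric_g-\nabla^2u>0,\qquad \Delta u<0.
\end{equation}
These expressions are linear in $u$, and on a compact set the condition is open in the $C^2$ topology.

We write $\nu$ for the outer unit normal of a boundary, and $\II$ for its second fundamental form, which is positive for a Euclidean ball. If $\phi$ vanishes on the boundary, then
\begin{equation}\label{eq-conf}
\II_{e^{2\phi}g}=\II_g+(\partial_\nu\phi)\,g .
\end{equation}

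\begin{definition}
A compact connected Riemannian $n$-manifold $(W,g)$ with smooth boundary is \emph{admissible} if $\II\geq0$ and there is a smooth function $u>0$ on $W$, called a \emph{weight}, such that $(g,u)$ is positive on all of $W$.
\end{definition}

For example, the closed unit ball of $\R^n$ is admissible, with $u(\xi)=2-|\xi|^2$.

Weights can be glued by taking a smoothed minimum. Fix a smooth concave function $\varphi$ on $(0,\infty)$ with $\varphi(t)=t$ for $t\leq\frac12$ and $\varphi(t)=1$ for $t\geq2$. Put $\mathrm m(u,v)=v\varphi(u/v)$. Then $\mathrm m(u,v)=\min\{u,v\}$ whenever $u/v\notin(\frac12,2)$.

\begin{lemma}\label{lem-min}
If $(g,u)$ and $(g,v)$ are positive, then so is $(g,\mathrm m(u,v))$.
\end{lemma}

\begin{proof}
The function $\mathrm m$ is concave, its partial derivatives $\mathrm m_1,\mathrm m_2$ are nonnegative, and $\mathrm m=\mathrm m_1u+\mathrm m_2v$. Hence $\nabla^2\mathrm m(u,v)\leq \mathrm m_1\nabla^2u+\mathrm m_2\nabla^2v$, and \eqref{eq-pos} follows.
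\end{proof}

\begin{proposition}\label{prop-limit}
Every admissible $(W,g)$ is a Gromov--Hausdorff limit of closed $(n+1)$-manifolds with $\Ric>0$.
\end{proposition}

\begin{proof}
By \eqref{eq-conf}, an arbitrarily $C^2$-small conformal change makes $\II>0$, so we may assume this. Let $s$ be the distance to $\partial W$. On a collar we have $-\nabla^2s\geq c\,(g-ds^2)$ with $c>0$, and
\[
-\frac{\nabla^2\sqrt s}{\sqrt s}=\frac{ds^2}{4s^2}-\frac{\nabla^2s}{2s}.
\]
So $(g,\sqrt s)$ is positive on $\{0<s\leq s_0\}$ for some $s_0>0$. Choose $\ell$ with $\ell\sqrt{s}>2u$ along $\{s=s_0\}$. Put $w=\mathrm m(u,\ell\sqrt s)$ on $\{s\leq s_0\}$ and $w=u$ elsewhere. Then $(g,w)$ is positive in the interior of $W$, and $w=\ell\sqrt s$ near $\partial W$. Define
\[
M_\epsilon=\{(b,\zeta)\in W\times\R^2:|\zeta|=\epsilon w(b)\}.
\]

Near $\partial W$ this is the graph $s=|\zeta|^2/a^2$, where $a=\epsilon\ell$. Thus $M_\epsilon$ is a smooth closed manifold. On this graph the defining function $|\zeta|^2/a^2-s$ has Hessian $2a^{-2}|d\zeta|^2-\nabla^2s$ and gradient of length $J=(1+4s/a^2)^{1/2}$. The principal curvatures are therefore
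\[
\kappa_1=\frac{2}{a^2J},\qquad \kappa_2=\frac2{a^2J^3},\qquad \kappa_i\geq\frac cJ\quad(3\leq i\leq n+1).
\]
They are all positive, and
\[
\kappa_1\kappa_2=\frac4{(a^2+4s)^2},\qquad \kappa_1\kappa_i\geq\frac{2c}{a^2+4s}\quad(i\geq3).
\]
The curvature of $W\times\R^2$ is bounded. By the Gauss equation there is $s_1>0$ such that $\Ric>0$ on $M_\epsilon\cap\{s\leq s_1\}$ for all small $\epsilon$.

Over $\{s\geq s_1\}$ the metric is $g_\epsilon+\epsilon^2w^2d\theta^2$, where $g_\epsilon=g+\epsilon^2dw^2$ converges smoothly to $g$. So $\Ric>0$ there too, for small $\epsilon$.

Finally, the projection $M_\epsilon\to W$ is onto and $1$-Lipschitz, and its fibers have diameter $O(\epsilon)$. For small $\eta>0$, two points of $W$ at distance $d$ are joined by a curve of length at most $d+C\eta$ which consists of normal segments and a curve in $\{s\geq\eta\}$. Lifting this curve adds $O(\epsilon)$ to its length, for fixed $\eta$. Hence $M_\epsilon\to W$.
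\end{proof}

\section{Construction of the local model spaces}

We now modify an admissible manifold near a boundary point (Model I) and near an interior point (Model II).

Write $\xi=(y,z)\in\R^{n-1}\times\R$ and $r=|\xi|$. Let $g_E$ be the Euclidean metric, $e_n=(0,1)$, and $\R^n_+=\{z\geq0\}$. For a matrix valued function $h$ we use the pointwise, scale invariant norm
\[
\|h\|=|h|+r|Dh|+r^2|D^2h|.
\]
Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The constants $c,C>0$ may depend on everything fixed earlier, but not on the parameter being chosen. Bi-Lipschitz equivalences of pointed spaces preserve base points, and $t^{-1}Y$ denotes $Y$ with its distances divided by $t$.

\subsection{Model I}

A \emph{model domain} is a set $\Omega=\{z\geq q(y)\}\subset\R^n$, where $q$ is smooth and convex, and $q(y)=|Ay|$ outside a compact set for some invertible matrix $A$. Convexity gives $q(y)\geq|Ay|$ for all $y$, and then smoothness gives $q(0)>0$. Let $\cQ$ be the class of pointed spaces $(Q,0)$, where $Q$ is a closed convex set with $[0,\infty)e_n\subset Q\subset\R^n_+$.

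\begin{lemma}\label{lem-model1}
Let $W$ be admissible, $p\in\partial W$, $U$ a neighborhood of $p$, and $L>1$. Let $\Omega$ be a model domain and $o\in\Omega$. There are a space $(W^*,p)$ which is $L$-bi-Lipschitz to $(W,p)$, admissible manifolds $W_j$ obtained by changing $W$ inside $U$, points $p_j\in W_j$, and numbers $\lambda_j\to0$, such that $(W_j,p_j)\to(W^*,p)$ and the following hold.
\begin{enumerate}
\item For each $R$ and all large $j$, the $R$-ball about $p_j$ in $\lambda_j^{-1}W_j$ is isometric to the $R$-ball about $o$ in $\Omega$. If $o\in\partial\Omega$, then $p_j\in\partial W_j$.
\item If $t_j\to0$, every subsequential limit of $(t_j^{-1}W_j,p_j)$ belongs to $\cQ$ or is a limit of rescalings of $(\Omega,o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Constructing $W^*$.}
After a $C^2$-small conformal change supported in $U$, we may assume by \eqref{eq-conf} that $\II>0$ at $p$. Take coordinates inside $U$, centered at $p$, in which $W$ is $\{z\geq0\}$ and $g(0)=g_E$. For small $\tau$ and $a$ put
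\[
q_a(y)=a\,\chi(|y|/\tau)\,|y|,
\]
and let $W^*$ be $W$ with the set $\{0\leq z<q_a(y)\}$ removed. Let $\Gamma^k$ be the matrices of Christoffel symbols. For $y\neq0$,
\[
\nabla^2(q_a-z)=D^2q_a+\Gamma^n-\sum_{i<n}(\partial_iq_a)\Gamma^i .
\]
At $p$, the restriction of $\Gamma^n$ to $\{dz=0\}$ is $\II$. Fix $\tau$ so small that this restriction is at least $c$ on $\{r\leq4\tau\}$. We have $|Dq_a|\leq Ca$, and $D^2q_a\geq-Ca$ because $|y|$ is convex. So for small $a$, the boundary of $W^*$ satisfies $\II\geq0$ away from $p$.

The map $(y,z)\mapsto(y,z+\chi(z/\tau)q_a(y))$ is a homeomorphism $W\to W^*$ whose bi-Lipschitz constant tends to $1$ as $a\to0$. Fix $a$ so small that $W^*$ is $L$-bi-Lipschitz to the original $W$. In $\{r\leq\tau\}$, the set $W^*$ coincides with the cone
\[
K=\{z\geq a|y|\}.
\]

\textbf{Step 2: Constructing the weight.}
On $K\setminus\{0\}$ define
\[
v=(2z^2-a^2|y|^2)^{1/4}.
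\]
The function $v^2$ is a Lorentzian norm. Its Hessian is negative semidefinite, and the kernel is the radial line, on which $d(v^2)\neq0$. Hence $D^2v<0$, and by homogeneity
\begin{equation}\label{eq-v}
-D^2v\geq c\,r^{-2}v\,g_E,\qquad |Dv|\leq Cr^{-1}v .
\end{equation}

Let $G_1$ be the inner product $a^2|A^{-1}y|^2+z^2$, and put $G_\beta=(1-\beta)g_E+\beta G_1$ for $\beta\in[0,1]$. The linear map $P(y,z)=(a^{-1}Ay,z)$ is an isometry from $(\R^n,g_E)$ to $(\R^n,G_1)$. It maps $\Omega$ to a convex subset of $K\setminus\{0\}$ which agrees with $K$ outside a compact set.

Call a metric $h$ on a part of $K\setminus\{0\}$ \emph{$\mu$-flat} if at each point $\|h-G_\beta\|\leq\mu$ for some $\beta\in[0,1]$, which may depend on the point. For small $\mu$, such a metric has Christoffel symbols $O(\mu/r)$ and curvature $O(\mu/r^2)$. By \eqref{eq-v} and the convexity of $K$, there is $\mu_0>0$ such that for every $\mu$-flat $h$ with $\mu\leq\mu_0$,
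\begin{equation}\label{eq-flat}
(h,v)\text{ is positive},\qquad \II_h\geq-C\mu r^{-1}h\ \text{ on }\partial K .
\end{equation}

Since $\|g-g_E\|\leq Cr$, the pair $(g,v)$ is positive on $K\cap\{0<r\leq\tau_1\}$ for some $\tau_1<\tau$. Choose $\ell$ with $\ell v>2u$ on $K\cap\{r=\tau_1\}$, and replace $u$ by $\mathrm m(u,\ell v)$ on $\{r\leq\tau_1\}$. By Lemma \ref{lem-min} we obtain a positive pair on $W^*\setminus\{p\}$. Its weight equals $\ell v$ near $p$, because $v\to0$ at $p$.

\textbf{Step 3: Constructing $g_j$.}
Choose smooth functions $\beta,\zeta:\R\to[0,1]$ such that $\beta=0$ on $(-\infty,2]$, $\beta=1$ on $[3,\infty)$, $\zeta=1$ on $[2,3]$, and $\zeta=0$ outside $[1,4]$. For large $j$ put
\[
\sigma=-\frac{\log r}{j},\qquad \psi=\frac{a^2|y|^2-z^2}{r^2},
\]
\[
h_j=(1-\beta(\sigma))g+\beta(\sigma)G_1,\qquad g_j=\exp\big(2j^{-1/2}\zeta(\sigma)\psi\big)\,h_j .
\]
Then $g_j=g$ for $r\geq e^{-j}$, and $g_j=G_1$ for $r\leq e^{-4j}$. On $\{r\leq e^{-j}\}$, the metric $h_j$ is $Cj^{-1}$-flat and $g_j$ is $Cj^{-1/2}$-flat. By \eqref{eq-flat}, $g_j$ and the weight of Step 2 form a positive pair for large $j$.

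On $\partial K$ we have $\psi=0$ and $\partial_\nu\psi\geq c/r$. So \eqref{eq-conf} gives
\[
\II_{g_j}\geq\II_{h_j}+c\,j^{-1/2}\zeta(\sigma)\,r^{-1}h_j .
\]
Where $2\leq\sigma\leq3$, this is at least $(cj^{-1/2}-Cj^{-1})r^{-1}h_j>0$. Elsewhere $h_j$ equals $g$ or $G_1$, and $\II_{h_j}\geq0$. Thus $\II_{g_j}\geq0$ away from $p$.

\textbf{Step 4: Constructing $W_j$.}
Put $\lambda_j=e^{-5j}$, and replace $K$ by its subset $\lambda_jP\Omega$. The two sets differ only in $\{r\leq C\lambda_j\}$, where $g_j=G_1$. The result $W_j$ is a smooth manifold with $\II\geq0$. It does not contain the vertex, so it is admissible.

Let $p_j=\lambda_jPo$. Then (1) holds since $e^{-4j}/\lambda_j\to\infty$. The spaces $W_j$ and $W^*$ differ only in $\{r\leq e^{-j}\}$, which has diameter $O(e^{-j})$ in both. Hence $(W_j,p_j)\to(W^*,p)$.

For (2), pass to a subsequence. If $\lambda_j/t_j$ is bounded below, (1) shows that the limit is a limit of rescalings of $(\Omega,o)$. Otherwise we may assume $\lambda_j/t_j\to0$. In the coordinates $\xi/t_j$, the convex domains $(\lambda_j/t_j)P\Omega$ converge to $K$ and the base points converge to $0$. The rescaled metrics are uniformly comparable with $g_E$. The oscillation of $\sigma$ on any fixed annulus is $O(1/j)$, so a subsequence of these metrics converges to a constant metric $G_\beta$, locally uniformly away from $0$. The limit is $(K,G_\beta,0)$. A linear change of the variable $y$ identifies it with a member of $\cQ$.
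\end{proof}

\subsection{Model II}

The second model creates a new boundary component near an interior point. It requires $n\geq3$. For a positive function $V(r)$ put
\[
\gamma_V=V^{-1}dr^2+r^2g_{\sphere^{n-1}}+Vd\theta^2 .
\]
The Ricci eigenvalues of $\gamma_V$, in the $(r,\theta)$-plane and along the sphere respectively, are
\begin{equation}\label{eq-V}
-\frac12\Big(V''+\frac{n-1}rV'\Big),\qquad \frac{(n-2)(1-V)-rV'}{r^2}.
\end{equation}
For $V=1-\epsilon\sqrt r-\mu^{n-2}r^{2-n}$ they do not depend on $\mu$, and they equal
\begin{equation}\label{eq-V2}
\frac{2n-3}8\,\epsilon r^{-3/2},\qquad \frac{2n-3}2\,\epsilon r^{-3/2}.
\end{equation}
Let $\Sigma$ be the Schwarzschild slice $[1,\infty)\times\sphere^{n-1}$ with the metric $(1-r^{2-n})^{-1}dr^2+r^2g_{\sphere^{n-1}}$, based at a boundary point. In the arclength coordinate it is a smooth manifold with boundary.

\begin{lemma}\label{lem-model2}
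Let $n\geq3$, let $W$ be admissible, $p$ an interior point, $U$ a neighborhood of $p$, and $L>1$. There are a space $(W^*,p)$ which is $L$-bi-Lipschitz to $(W,p)$, admissible manifolds $W_j$ obtained by changing $W$ inside $U$, and points $p_j\in\partial W_j$, such that $(W_j,p_j)\to(W^*,p)$ and the following hold.
\begin{enumerate}
\item $(t_j^{-1}W_j,p_j)\to\R^n$ for some sequence $t_j\to0$.
\item If $t_j\to0$, every subsequential limit of $(t_j^{-1}W_j,p_j)$ is $\R^n$, $(\R^n_+,0)$, or a rescaling of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Constructing $W^*$.}
Normalize $u(p)=1$ and take normal coordinates at $p$, inside $U$. Put $\gamma=g+u^2d\theta^2$ and $\gamma_0=g_E+d\theta^2$. For $V_0=1-\epsilon\sqrt r$ let $k=\gamma_{V_0}-\gamma_0$. Then
\[
\|\gamma-\gamma_0\|\leq Cr,\qquad \|k\|\leq C\epsilon\sqrt r .
\]
The tensor $r^2\Ric$ is a smooth function of $(\gamma,rD\gamma,r^2D^2\gamma)$, and $\Ric_{\gamma_0}=0$. Estimating its mixed second difference, we get
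\[
|\Ric_{\gamma+k}-\Ric_\gamma-\Ric_{\gamma_0+k}|\leq Cr^{-2}\|\gamma-\gamma_0\|\,\|k\|\leq C\epsilon r^{-1/2}.
\]
By \eqref{eq-V2} and $\Ric_\gamma>0$, there is $\tau>0$, independent of $\epsilon\in(0,1)$, with $\Ric_{\gamma+k}>0$ on $\{0<r\leq2\tau\}$. For small $\epsilon$, the metric $\gamma+\chi(r/\tau)k$ then has $\Ric>0$ away from $r=0$, since it is $C^2$-close to $\gamma$ on $\{r\geq\tau\}$.

Fix such an $\epsilon$. For small $\tau_1$ put
\[
\gamma^*=\gamma+\chi(r/\tau)k-\chi(r/\tau_1)(\gamma-\gamma_0).
\]
On $\{r\leq2\tau_1\}$ we have $\|\gamma^*-\gamma_{V_0}\|\leq Cr$, and hence $\Ric_{\gamma^*}\geq c\epsilon r^{-3/2}-Cr^{-1}>0$. Thus $\gamma^*=g^*+(u^*)^2d\theta^2$ defines a positive pair on $W\setminus\{p\}$, and $\gamma^*=\gamma_{V_0}$ on $\{r\leq\tau_1\}$. If $\epsilon$ and $\tau_1$ are small enough, $W^*=(W,g^*)$ is $L$-bi-Lipschitz to $W$.

\textbf{Step 2: Constructing $W_j$.}
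For small $\mu>0$ put
\[
V=1-\epsilon\sqrt r-\chi(2r/\tau_1)\,\mu^{n-2}r^{2-n}.
\]
As $\mu\to0$, the function $V(\mu\rho)$ converges to $1-\rho^{2-n}$, smoothly on compact subsets of $(0,\infty)$. So $V$ has a simple zero $r_\mu=(1+o(1))\mu$ and is positive on $(r_\mu,\tau_1]$. Remove $\{r<r_\mu\}$, and replace $\gamma^*$ by $\gamma_V$ on $\{r_\mu<r\leq\tau_1\}$. The Ricci curvature stays positive. For $r\leq\tau_1/2$ this is \eqref{eq-V2}, and for $r\geq\tau_1/2$ the change is $C^2$-small.

Let $s$ be the distance from $\{r=r_\mu\}$. The function $r(s)$ solves
\[
r''=\tfrac12V'(r),\qquad r(0)=r_\mu,\qquad r'(0)=0 .
\]
So the new base metric $g=ds^2+r(s)^2g_{\sphere^{n-1}}$ is smooth, and the new boundary is totally geodesic. The function $u=\sqrt V=r'(s)$ is smooth as well. Let $W_j$ be this manifold for a sequence $\mu=\mu_j\to0$, and let $p_j$ be a point of the new boundary.

\textbf{Step 3: Constructing the weight.}
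The function $u$ vanishes at $s=0$, so it has to be corrected. By \eqref{eq-V} and \eqref{eq-V2}, $rV'<n-2$ at $r=r_\mu$. Hence at $s=0$ the Ricci eigenvalue of $g$ along the sphere is
\[
\frac{n-2}{r^2}-\frac{V'}{2r}>0 .
\]
For $w=1-\Lambda s^2$ we have, at $s=0$,
\[
w\Ric_g-\nabla^2w=\Ric_g+2\Lambda\,ds^2,\qquad \Delta w=-2\Lambda .
\]
Taking $\Lambda$ large, we find that $(g,w)$ is positive on a collar $\{s\leq s_0\}$. For small $\kappa>0$, the function $u+\kappa\chi(2s/s_0)w$ is then a weight. On $\{s\leq s_0/2\}$ this follows from the linearity of \eqref{eq-pos}, and elsewhere from its openness. Thus $W_j$ is admissible.

\textbf{Step 4: The limits.}
By the equation for $r(s)$, the spaces $(\mu_j^{-1}W_j,p_j)$ converge smoothly to $\Sigma$ on bounded sets. Moreover, for $2\mu_j\leq R\leq\tau_1$ the region $\{r\leq R\}$ of $W_j$ has diameter at most $CR$. It follows that $(W_j,p_j)\to(W^*,p)$.

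Let $t_j\to0$. If $t_j/\mu_j\to0$, the limit of $(t_j^{-1}W_j,p_j)$ is $(\R^n_+,0)$. If $t_j/\mu_j\to b\in(0,\infty)$, it is $b^{-1}\Sigma$. If $t_j/\mu_j\to\infty$, then $V(t_j\rho)\to1$ locally uniformly in $\rho>0$, and the diameter bound shows that the limit is $\R^n$.
\end{proof}

\section{Connecting $\R^n_+$ and $\R^k$}

We combine the two models into one operation which starts and ends at a boundary point. On the way it passes close to $\R^k$, and to no other Euclidean space.

Fix a metric $\bd$ which induces pointed Gromov--Hausdorff convergence on isometry classes of pointed proper length spaces. Let $\cM$ be the set of pointed limits of complete $(n+1)$-manifolds with $\Ric\geq0$. It is compact and invariant under scaling. By Proposition \ref{prop-limit}, it contains all pointed admissible manifolds, and hence also the spaces $W^*$ above.

Fix a smooth even convex function $f$ with $f(t)=|t|$ for $|t|\geq\frac12$. For $1\leq k\leq n-1$, write $y=(y',y'')\in\R^{k-1}\times\R^{n-k}$ and fix a unit vector $e\in\R^{n-k}$. For $R\geq1$ consider the model domain and boundary point
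\[
\Omega_R=\{z\geq f(|(y',Ry'')|)\},\qquad o_R=(0,e/R,1).
\]
Let $\cT_k$ be the closure of $\cQ\cup\{(b\,\Omega_R,b\,o_R):b>0,\ R\geq1\}$. For $n\geq3$, let $\cT_n$ consist of $\R^n$, the half-space with an arbitrary base point, and the rescalings of $\Sigma$. Every $\cT_k$ is closed and contains $(\R^n_+,0)$.

\begin{lemma}\label{lem-class}
The only Euclidean space in $\cT_k$ is $\R^k$. If $k<n$, then $(\sqrt R\,\Omega_R,\sqrt R\,o_R)\to\R^k$ as $R\to\infty$.
\end{lemma}

\begin{proof}
This is clear for $k=n$, so let $k<n$. A sequence of closed convex sets containing $0$ subconverges in the local Hausdorff sense, and the limit is also the pointed Gromov--Hausdorff limit. A convex set containing $0$ is isometric to a Euclidean space only if it is a linear subspace. The class $\cQ$ is closed and contains no subspace. It remains to examine a limit $Q$ of sets $Q_j=b_j(\Omega_{R_j}-o_{R_j})$. After passing to a subsequence, one of three cases occurs.

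If $b_j\leq b$ for all $j$, then $[0,\infty)e_n\subset Q\subset\{z\geq-b\}$. So $Q$ is not a subspace.

Suppose that $b_j/R_j\geq\kappa>0$. The set $\Omega_R$ contains the ball of radius $1/(4R)$ about $e_n$. By convexity, $Q_j$ contains the ball of radius $\kappa/4$ about $(0,-\kappa e,0)$. Also, $Q_j$ lies on one side of a hyperplane through $0$. Both properties pass to $Q$, so $Q$ is not a subspace.

Suppose that $b_j\to\infty$ and $b_j/R_j\to0$. Since $|y''|\leq z/R$ on $\Omega_R$, the points of $Q_j$ of norm at most $\rho$ satisfy $|y''|\leq(2b_j+\rho)/R_j\to0$. On the other hand, $\Omega_R$ contains the ball of radius $\frac14$ about $e_n$ in the $k$-plane $\{y''=0\}$, and $|e_n-o_R|=1/R$. Hence $Q=\{y''=0\}=\R^k$.
\end{proof}

Let $\cT$ be a nonempty closed class of pointed spaces. For $Y,Y'\in\cM$ put
\[
D_Y(t)=\bd(t^{-1}Y,\cT),\qquad \delta(Y,Y')=\bd(Y,Y')+\sup_{0<t\leq1}\big(D_{Y'}(t)-D_Y(t)\big)_+ .
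\]
The quantity $\delta$ is not symmetric, but it satisfies the triangle inequality.

\begin{lemma}\label{lem-delta}
Let $Y_j\to Y$ in $\cM$. Then $\delta(Y,Y_j)\to0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $Y_j$ is $L_j$-bi-Lipschitz to $Y$, and $L_j\to1$.
\item[(b)] Whenever $t_j\to0$, all subsequential limits of $t_j^{-1}Y_j$ lie in $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, $D_{Y_j}(t_j)\geq D_Y(t_j)+c$ for some $t_j\in(0,1]$ and $c>0$. We may assume that $t_j\to t$, $t_j^{-1}Y\to Z$ and $t_j^{-1}Y_j\to Z'$. Then $\bd(Z',\cT)\geq\bd(Z,\cT)+c$. But $Z'=Z$ if (a) holds or if $t>0$, and $Z'\in\cT$ in the remaining case.
\end{proof}

\begin{proposition}\label{prop-connect}
Let $1\leq k\leq n$, with $n\geq3$ if $k=n$, and suppose that $\cT\supset\cT_k$. Let $W$ be admissible, $p\in\partial W$, $U$ a neighborhood of $p$, and $\epsilon>0$. Then $W$ can be changed inside $U$ to an admissible manifold $W'$, with a point $p'\in\partial W'$ in the part replacing $U$, such that
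\[
\delta\big((W,p),(W',p')\big)<\epsilon,\qquad \bd\big((t^{-1}W',p'),\R^k\big)<\epsilon\quad\text{for some }t<\epsilon .
\]
\end{proposition}

\begin{proof}
Let $k<n$. Choose $R$ with $\bd((\sqrt R\,\Omega_R,\sqrt R\,o_R),\R^k)<\epsilon$, and apply Lemma \ref{lem-model1} to $(\Omega_R,o_R)$. By Lemma \ref{lem-delta}(a), $\delta(W,W^*)<\epsilon/2$ if $L$ is close to $1$. By Lemma \ref{lem-delta}(b), $\delta(W^*,W_j)\to0$. Take $(W',p')=(W_j,p_j)$ and $t=\lambda_j/\sqrt R$ with $j$ large.

Let $k=n$. Any blow-up limit of $W$ with varying base points is $\R^n$ or a pointed half-space. By Lemma \ref{lem-delta}(b), there is an interior point $\bar p\in U$ with $\delta((W,p),(W,\bar p))<\epsilon/2$. Apply Lemma \ref{lem-model2} at $\bar p$, and conclude as in the first case.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}

We first show that the conditions are necessary, using Theorem \ref{thm-three}, which is proved independently in the next section. If $N\in E(x)$, the approximating sequence does not collapse, by Colding's volume convergence theorem \cite{Col}. Every tangent cone of $X$ then has Hausdorff dimension $N$ \cite{CC97}, so $E(x)=\{N\}$. The pair $(3,\{1,2\})$ is excluded by Theorem \ref{thm-three}.

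Conversely, $S=\{N\}$ is realized by any smooth manifold. Let $W_0$ be the closed unit ball of $\R^n$. Its boundary points realize $S=\emptyset$, and its interior points realize $S=\{n\}$. In the other cases of (ii), $S$ is nonempty and Proposition \ref{prop-connect} applies to every $k\in S$. Put
\[
\cT=\bigcup_{k\in S}\cT_k,
\]
and choose a sequence $k_i\in S$ which takes each value infinitely often.

Take $p_0\in\partial W_0$. Given $(W_{i-1},p_{i-1})$, apply Proposition \ref{prop-connect} with $k=k_i$ and $\epsilon=\epsilon_i\leq2^{-i}$ to obtain $(W_i,p_i)$ and a scale $t_i<\epsilon_i$. We take every neighborhood $U$ disjoint from the closed ball of radius $\frac12$ about the center of $W_0$. We choose $\epsilon_i$ so small that the finitely many open conditions
\begin{equation}\label{eq-keep}
\operatorname{diam}W_i<3,\qquad \bd\big((t_l^{-1}W_i,p_i),\R^{k_l}\big)<\epsilon_l\quad(1\leq l<i)
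\end{equation}
are inherited from $W_{i-1}$.

The sequence $(W_i,p_i)$ is Cauchy in $\cM$, so it converges to a compact space $(X,x)$. By Proposition \ref{prop-limit} and a diagonal argument, $X$ is a limit of closed $N$-manifolds with $\Ric>0$. It contains an open ball isometric to a Euclidean $n$-ball, and such a ball has positive limit measure. So $\dim X=n$.

Letting $i\to\infty$ in \eqref{eq-keep} gives $\bd((t_l^{-1}X,x),\R^{k_l})\leq\epsilon_l$ for every $l$. Since $t_l\to0$, we get $S\subset E(x)$.

For the reverse inclusion, the bounds on $\delta$ give
\[
D_X(t)\leq D_{W_i}(t)+2^{-i}\qquad\text{for all }i\text{ and }0<t\leq1 .
\]
As $p_i$ is a boundary point of a smooth manifold and $(\R^n_+,0)\in\cT$, we have $D_{W_i}(t)\to0$ as $t\to0$. Hence $D_X(t)\to0$, and every tangent cone at $x$ belongs to $\cT$. Lemma \ref{lem-class} gives $E(x)\subset S$. \qed

\section{Proof of Theorem \ref{thm-three}}

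We begin with a topological lemma, which needs no curvature assumption. Write $B_\rho=B_\rho(p)$.

\begin{lemma}\label{lem-top}
Let $M$ be a complete $3$-manifold, $p\in M$ and $T\geq100$. Let $F:B_{T^2}\to\R^2$ be smooth, with $F(p)=0$ and
\[
\big||F(a)-F(b)|-d(a,b)\big|<1\qquad\text{for all }a,b.
\]
Suppose that every point of the circle of radius $2T$ is at distance less than $1$ from the image of $F$. Then for $s=1$ or $s=T$, the homomorphism $\pi_1(B_{3s})\to\pi_1(B_{Ts})$ has infinite image.
\end{lemma}

\begin{proof}
Let $B'_\rho$ be the preimage of $B_\rho$ in the orientation double cover of $M$, and let $F'$ be the pullback of $F$. Suppose that both images are finite. Then every loop in $B'_{3s}$ has a power which is contractible in $B'_{Ts}$. So the maps
\[
H_1(B'_3;\R)\to H_1(B'_T;\R),\qquad H_1(B'_{3T};\R)\to H_1(B'_{T^2};\R)
\]
are zero.

Let $\alpha$ be a smooth $1$-form on $\R^2$ which equals the angle form $d\vartheta$ outside the unit disc. The closed $2$-form $(F')^*d\alpha$ has compact support in $B'_3$. By Poincar\'e duality, the vanishing of the first map means that $H^2_c(B'_3)\to H^2_c(B'_T)$ is zero. So $(F')^*d\alpha=d\beta$, where $\beta$ has compact support in $B'_T$. The form
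\[
\omega=(F')^*\alpha-\beta
\]
is closed on $B'_{T^2}$, and it equals $(F')^*d\vartheta$ outside $B'_T$.

Choose points $w_1,\dots,w_m$ going once around the circle of radius $2T$, with consecutive distances at most $1$. Choose $a_i$ with $|F(a_i)-w_i|<1$, and join consecutive points $a_i$ cyclically by minimal geodesics. These have length less than $4$, and they form a loop $c$ in $B_{3T}\setminus B_T$. The image of the $i$-th geodesic stays within distance $6$ of $w_i$, so $F\circ c$ winds once around $0$. The loop $c$ traversed twice lifts to a loop in $B'_{3T}$, on which $\omega$ has integral $\pm4\pi$. This contradicts the vanishing of the second map.
\end{proof}

We will use the following facts about limits $(Y,y)$ of pointed $3$-manifolds $(M_i,p_i)$ with $\Ric\geq-\delta_i\to0$. They are local, and hold as soon as $B_{R_i}(p_i)$ has compact closure for some $R_i\to\infty$ (compare \cite{KW}).
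\begin{itemize}
\item $Y$ has Hausdorff dimension at most $3$, and every line in $Y$ splits off a factor $\R$ \cite{CC96,CC97}.
\item If a ball in $Y$ is isometric to a Euclidean $3$-ball, the volumes of the approximating balls converge to its volume. Conversely, if $\Vol B_R(p_i)\to\frac43\pi R^3$ for every $R$, then $Y=\R^3$ \cite{Col,CC96}.
\item If $\Gamma_i$ are closed groups of isometries of $M_i$, a subsequence converges equivariantly to a closed group $G$ of isometries of $Y$, and $M_i/\Gamma_i\to Y/G$ \cite{FY}.
\end{itemize}

\begin{proposition}\label{prop-cover}
Let $(M_i,p_i)\to(\R^2,0)$, where the $M_i$ are complete $3$-manifolds with $\Ric\geq-\delta_i\to0$. Let $0<t_i\leq1$. Then every subsequential limit of $(t_i^{-1}M_i,p_i)$ is isometric to $\R^3/G$, for some closed group $G$ of isometries.
\end{proposition}

\begin{proof}
Choose $T_i\to\infty$ so slowly that $T_i^2\delta_i\to0$ and there are pointed Gromov--Hausdorff approximations from $B_{T_i^2}(p_i)$ to the Euclidean disc of radius $T_i^2$, with errors tending to $0$. After smoothing them by a partition of unity, we can apply Lemma \ref{lem-top} to obtain $s_i\in\{1,T_i\}$. Replacing $M_i$ by $s_i^{-1}M_i$ and $t_i$ by $t_i/s_i$ preserves the hypotheses. So we may assume that $s_i=1$.

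Let $(\hat U_i,\hat p_i)$ be the universal cover of $B_{T_i}(p_i)$, with deck group $\Gamma_i$. The image of $\pi_1(B_3(p_i))$ is an infinite subgroup of $\Gamma_i$, generated by loops of length at most $7$. Hence for each $\rho$ and all large $i$, the orbit $\Gamma_i\hat p_i$ contains a point whose distance from $\hat p_i$ lies in $[\rho,\rho+7]$. Pass to an equivariant limit $(\hat Y,\hat y,\hat G)$. Then $\hat Y/\hat G=\R^2$, and the orbit $\hat G\hat y$ is unbounded.

Write $\hat Y=\R^l\times Z$, where $Z$ contains no line, and let $\pi=(\pi^1,\pi^2):\hat Y\to\R^2$ be the quotient map. The first coordinate axis lifts to a line through $\hat y$. Its Busemann functions satisfy $b_\pm\leq\pm\pi^1$, since $\pi$ is $1$-Lipschitz, and $b_++b_-=0$, by the splitting theorem. So $\pi^1=b_+$ is a linear function on $\R^l$, and the same holds for $\pi^2$. Thus $l\geq2$. If $l=2$, then $\hat G\hat y=\{0\}\times Z$. In that case $Z$ is homogeneous and unbounded, so it contains a line, which is a contradiction. Therefore $l\geq3$ and $\hat Y=\R^3$.

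By volume convergence and the Bishop--Gromov inequality, $\Vol B_\rho(\hat p_i)/(\frac43\pi\rho^3)\to1$ uniformly for $\rho$ in bounded subsets of $(0,\infty)$. Hence $(t_i^{-1}\hat U_i,\hat p_i)\to\R^3$. Taking an equivariant limit of this sequence proves the claim.
\end{proof}

\begin{lemma}\label{lem-quot}
Let $G$ be a closed nondiscrete group of isometries of $\R^3$, and let $y\in Y=\R^3/G$. If $Y$ is not isometric to $\R^2$, there are a $1$-Lipschitz map $\phi:\R^2_+\to Y$ and a constant $b$ such that $B_\rho(y)\subset\phi(B_{\rho+b}(0))$ for all $\rho>0$.
\end{lemma}

\begin{proof}
We take for $\phi$ the restriction of the quotient map to a half-plane. Changing $y$, or the origin of the half-plane, only changes $b$. The group $G$ contains a nontrivial one-parameter subgroup $H$.

Suppose that $H$ consists of rotations or screw motions about an axis. Fix a point $O$ on the axis and a half-plane bounded by the axis. Any point can be moved into the half-plane by an element of $H$ with rotation angle at most $2\pi$. This changes its distance from $O$ by a bounded amount, which proves the claim in this case.

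Suppose that $H$ consists of translations. Since $Y\neq\R^2$, there is a point $O$ with $GO\neq HO$. The plane $\Pi$ through $O$ orthogonal to $HO$ then contains a point $O'\in GO\setminus\{O\}$. In any $G$-orbit, a point $\xi$ nearest to $O$ lies in $\Pi$ and satisfies $|\xi-O|\leq|\xi-O'|$. This inequality defines the required half-plane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-three}]
Suppose that $x\in\WR_2(X)\setminus\mathcal R_2(X)$. Since one tangent cone is two-dimensional, the approximating sequence collapses. The continuous function
\[
h(t)=\bd\big((t^{-1}X,x),\R^2\big)
\]
satisfies $\liminf_{t\to0}h=0<\limsup_{t\to0}h$.

Fix $\epsilon$ with $0<\epsilon<\limsup_{t\to0}h$, and choose $s_i\to0$ with $h(s_i)\to0$. For large $i$, let $t_i$ be the largest $t<s_i$ with $h(t)=\epsilon$. Then $t_i/s_i\to0$, since $\R^2$ is scale invariant. A subsequence of $(t_i^{-1}X,x)$ converges to a space $(Y,y)$ with
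\[
\bd(Y,\R^2)=\epsilon,\qquad \bd(\rho^{-1}Y,\R^2)\leq\epsilon\quad\text{for all }\rho\geq1 .
\]
Choose $M_i$ so far along the approximating sequence that $s_i^{-1}M_i\to\R^2$ and $t_i^{-1}M_i\to Y$, and that the latter sequence collapses. Proposition \ref{prop-cover} gives $Y=\R^3/G$. If $G$ were discrete, $Y$ would contain a Euclidean $3$-ball, contradicting volume convergence. So Lemma \ref{lem-quot} applies to $Y$.

Let $Y_\epsilon$ be a subsequential limit of $\rho^{-1}Y$ as $\rho\to\infty$. Then $\bd(Y_\epsilon,\R^2)\leq\epsilon$. By the Arzel\`a--Ascoli theorem, there is a pointed $1$-Lipschitz map from the closed unit half-disc onto the closed unit ball of $Y_\epsilon$. Letting $\epsilon\to0$, we obtain a $1$-Lipschitz map from the unit half-disc onto the unit disc. This is impossible, since such a map does not increase area.
\end{proof}

\section{Proof of Theorem \ref{thm-generic}}

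Here $n\geq3$. We first check that there are enough model domains.

\begin{lemma}\label{lem-dense}
Every pointed unbounded closed convex set $Q\subset\R^n$ is a pointed Gromov--Hausdorff limit of model domains.
\end{lemma}

\begin{proof}
After a rigid motion, the base point is $0$ and $Q+[0,\infty)e_n=Q$. For large $L$, the function
\[
q_L(y)=\min\{\bar z+L^2|y-\bar y|:(\bar y,\bar z)\in Q,\ \bar z\geq-L\}
\]
is convex and $L^2$-Lipschitz. Its epigraph contains $Q\cap\{z\geq-L\}$, and each point $(y,z)$ of the epigraph lies within distance $(z+L)/L^2$ of $Q$. So the epigraphs converge to $Q$ as $L\to\infty$. By mollification we may also assume that $q_L$ is smooth.

With $f$ as in Section 4, put $\mathrm M(a,b)=\frac{a+b}2+f(\frac{a-b}2)$. This function is convex and nondecreasing in each variable, and it equals $\max\{a,b\}$ when $|a-b|\geq1$. For large $\Lambda$, the function $\mathrm M(q_L(y)+\Lambda,2L^2|y|)$ is smooth and convex, and it equals $2L^2|y|$ outside a compact set. So it defines a model domain. It equals $q_L+\Lambda$ on a ball about $0$ whose radius tends to infinity with $\Lambda$. After translation by $-\Lambda e_n$, these domains therefore converge to the epigraph of $q_L$.
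\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-generic}]
Let $\cA$ be the Gromov--Hausdorff closure of the set of admissible $n$-manifolds in the space of compact metric spaces. It is a complete metric space. By Proposition \ref{prop-limit}, its members are limits of closed $N$-manifolds with $\Ric>0$.

Choose a $\bd$-dense sequence $Z_1,Z_2,\dots$ of pointed model domains. For $Y\in\cA$ define the open set
\[
O_{l,i}(Y)=\{y\in Y:\bd((t^{-1}Y,y),Z_l)<1/i\text{ for some }t<1/i\}.
\]
Membership is stable under convergence: if $(Y_j,y_j)\to(Y,y)$ and $y\in O_{l,i}(Y)$, then $y_j\in O_{l,i}(Y_j)$ for large $j$. Let $\cA_{l,i}$ be the set of $Y\in\cA$ in which every point is at distance less than $1/i$ from $O_{l,i}(Y)$. By stability and the compactness of $Y$, the set $\cA_{l,i}$ is open.

It is also dense. Let $W$ be admissible and $p\in W$. Apply Lemma \ref{lem-model2} at an interior point near $p$, and then Lemma \ref{lem-model1}, with the domain $Z_l$, at the new boundary point. This gives an admissible $(W',p')$, as close to $(W,p)$ as we wish, with $p'\in O_{l,i}(W')$. Do this successively at the points of a finite $\frac1{2i}$-dense subset of $W$, carrying all points along by Gromov--Hausdorff approximations. By stability, the points obtained earlier remain in $O_{l,i}$ if each change is small enough. The result lies in $\cA_{l,i}$ and is arbitrarily close to $W$.

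By Baire's theorem there is a space $X\in\bigcap_{l,i}\cA_{l,i}$. Since $O_{l,i'}(X)\subset O_{l,i}(X)$ for $i'\geq i$, each $O_{l,i}(X)$ is open and dense. Thus $\bigcap_{l,i}O_{l,i}(X)$ is a dense $G_\delta$ subset of $X$. At each of its points, every $Z_l$ is a tangent cone. The set of tangent cones at a point is closed, so by Lemma \ref{lem-dense} it contains every pointed unbounded closed convex subset of $\R^n$.

Finally, $X$ is a limit of $n$-dimensional Ricci limit spaces and has $\R^n$ as a tangent cone. Lower semicontinuity of the rectifiable dimension \cite{KL,Kit} gives $\dim X=n$.
\end{proof}

\end{document}
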